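# Closing up complete manifolds of positive scalar curvature in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge3$, each compact subset of a complete $n$-manifold of positive scalar curvature has a neighbourhood that embeds isometrically in a closed $n$-manifold of positive scalar curvature. This proves Gromov's non-compact domination conjecture in all dimensions. It also removes both the dimension bound and the contractibility hypothesis from the theorem of Lesourd, Unger and Yau on connected sums. The topological conclusions hold under a spectral hypothesis with the optimal constant.

## 1. Introduction

Throughout, $n\ge 3$, and PSC means $R>0$. A *domain* is a compact codimension-zero submanifold with smooth, possibly empty, boundary. Its outward normal is $\nu$, and its mean curvature is $H=\operatorname{div}\nu$. Its double is $D\Omega$.

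For $\gamma\ge0$, a metric satisfies $(P_\gamma)$ if
$$-\gamma\Delta w+Rw>0\quad\text{for some smooth } w>0 .$$
Thus $(P_0)$ is PSC, and PSC implies every $(P_\gamma)$. Put $\gamma_n=4n/(n-1)$.

A closed connected oriented manifold $Y^n$ belongs to the Schoen–Yau–Schick class $\mathcal C^n$ if there are $\alpha_1,\dots,\alpha_{n-2}\in H^1(Y;\mathbb Z)$ such that $[Y]\frown(\alpha_1\smile\dots\smile\alpha_{n-2})$ is not in the image of $\pi_2(Y)\to H_2(Y;\mathbb Z)$.

### Previous results

Lesourd, Unger and Yau [LUY] proved that for $Y\in\mathcal C^n$ the manifold $Y\#X$ has no complete PSC metric if $n=3$, and no $(\lambda,\rho)$-contractible one if $4\le n\le7$. The best later results known to me are the following.

* Following Chodosh–Li [CL], Chen [C1] removed the contractibility hypothesis for $n\le7$.
* Closed manifolds in $\mathcal C^n$ have no PSC metric in any dimension. This is due to Schoen–Yau [SY2, Theorem 1.3], and Jia [J] gives a different proof. Bi–Zhu [BZ1] treat enlargeable manifolds in all dimensions.
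* Wang–Zhang [WZa] treat area-enlargeable $Y$ and spin $X$ in all dimensions. Liu [L] proves a spectral version for $\gamma<\gamma_n$ when $X$ has spin universal cover, and shows that $\gamma_n$ is optimal on $T^{n-1}\times\mathbb R$. Chai and Sun exclude $(P_\gamma)$, $\gamma<\gamma_n$, on $T^n\#X$ for $n\le7$ (see [L, §1]).
* Gromov [G1, §4.7] conjectured that a closed manifold not dominated by a closed PSC manifold is not dominated by a complete one. Chen–Chu–Zhu [CCZ] proved this for aspherical manifolds of dimensions $3,4,5$.
* Using a method of Wang–Zhu [WZu], Chen [C2] proved that a complete orientable PSC manifold of dimension $n\le7$ is exhausted by domains carrying PSC metrics with minimal boundary. By doubling, this implies Gromov's conjecture for $n\le7$. The proof needs smooth $\mu$-bubbles.

### New results

**Theorem 1.** Let $n\ge3$, let $Y\in\mathcal C^n$, and let $X$ be any connected $n$-manifold without boundary.

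1. If $0\le\gamma<\gamma_n$, no complete metric on $Y\#X$ satisfies $(P_\gamma)$. In particular, none has $R>0$.
2. If a complete metric on $Y\#X$ has $R\ge0$, then it is flat and $X$ is compact.
3. If $\gamma\ge\gamma_n$, then $Y\#\mathbb R^n$ has a complete metric satisfying $(P_\gamma)$.

Theorem 1 comes from the following result, which has no topological hypothesis.

**Theorem 2.** Let $(M^n,g)$, $n\ge3$, be complete and connected, and let $K\subset M$ be compact.

1. If $g$ satisfies $(P_\gamma)$ for some $0\le\gamma<\gamma_n$, then $K$ lies in the interior of a connected domain $\Omega$ carrying a metric conformal to $g$ with $R>0$ and $H>0$. Hence $D\Omega$ has a PSC metric.
2. If $R_g>0$, both metrics can be chosen equal to $g$ near $K$.

Part 1 extends Chen's exhaustion result to all dimensions and to the spectral setting. Part 2 appears to be new even for $n=3$.

Let $M$ be oriented, and let $F:M\to B$ be a map to a connected CW complex that is locally constant outside a compact set. For every large domain $\Omega$, the set $F(\partial\Omega)$ is finite. So $F_*[\Omega,\partial\Omega]$ defines a class $F_*[M]\in H_n(B;\mathbb Z)$, independent of $\Omega$.

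**Theorem 3.** Suppose such an $M$ is connected and has a complete metric satisfying $(P_\gamma)$ with $\gamma<\gamma_n$. Then $F_*[M]$ is represented by a closed connected oriented PSC manifold, which is spin if $M$ is. In particular, Gromov's non-compact domination conjecture, as formulated in [CCZ], holds for all $n\ge3$.

**Theorem 4.** For a closed connected manifold $X$ of dimension $n-1\ge4$, the following are equivalent.

1. $X\times S^1$ has a PSC metric.
2. $X\times\mathbb R$ has a complete PSC metric.
3. $X\times[0,1]$ has a metric with $R\ge n(n-1)$ whose boundary components are at distance greater than $2\pi/n$.

Thus Rosenberg's $S^1$-stability conjecture, the Rosenberg–Stolz conjecture for $X\times\mathbb R$, and Gromov's band width conjecture are equivalent, manifold by manifold. They are known for $n=6,7$ [CRZ, R]. I do not prove these conjectures in higher dimensions.

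### Method

The main step is Proposition 5. It replaces a possibly singular $\mu$-bubble by a smooth domain with a smooth vector field. Passing from such a field to a conformal factor is the idea of [WZu, C2].

The proof of the proposition uses capillary regularization [SY1, E], Korevaar's gradient estimate [Ko], and the $(n-1)$-convexity of Riesz kernels (cf. [HL]). It also uses Gromov's idea of smoothing inner parallel sets [G2] (see also [BZ2]). The new point is to push the bubble inward by a variable distance, so that at each boundary point either the mean curvature is large or the normal is close to the vector field.

## 2. Standard tools

A set $A$ of locally finite perimeter is *$\Lambda$-minimizing* if
$$P(A;U)\le P(A';U)+\Lambda|A\triangle A'|$$
whenever $U$ is open and precompact and $A\triangle A'\Subset U$. It is *minimizing* if $\Lambda=0$. Its boundary means the support of its perimeter measure. We use the following classical facts; see [Gi], [M, Part III] and [E, Appendix A].

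**(G1)** Suppose $A_j$ is $\Lambda_j$-minimizing for a metric $g_j$, where $g_j$ converges smoothly and $\Lambda_j\to\Lambda$. Then a subsequence converges in $L^1_{\rm loc}$ to a $\Lambda$-minimizing set, and the boundaries converge locally in the Hausdorff sense.

**(G2)** Near a regular boundary point of the limit, the $\partial A_j$ are eventually regular and converge as $C^1$ graphs. Regular points are dense in the boundary. In ambient dimension $m$, the singular set is closed and has Hausdorff dimension at most $m-8$; it is empty if $m\le7$.

**(G3)** A minimizing set in $\mathbb R^m$ that has nonempty boundary and lies in a half-space is a half-space. Consequently, a boundary point of a $\Lambda$-minimizing set touched by an interior ball is regular.

We also use doubling [GL1, Theorem 5.7], in the local form of [BH].

**(D)** A metric with $R>0$ and $H>0$ on a compact manifold can be changed, in an arbitrarily small collar of the boundary, to one that doubles to a smooth PSC metric.

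## 3. A smooth substitute for a singular $\mu$-bubble

**Proposition 5.** Let $(N^n,g)$ be compact and connected, with nonempty boundary. Let $h\ge0$ be smooth, with $H+h>0$ on $\partial N$. Let $K\subset\operatorname{int}N$ be a nonempty compact set near which $h=0$.

For every $\varepsilon>0$ there are a domain $\Omega\subset\operatorname{int}N$ with $K\subset\operatorname{int}\Omega$, and a smooth vector field $Z$ on $\Omega$, such that:

* **(a)** $|Z|\le1$, and $\operatorname{div}Z\le-h+\varepsilon$ on $\Omega\cap\operatorname{supp}h$;
* **(b)** $H+h\langle Z,\nu\rangle>0$ on $\partial\Omega$;
* **(c)** $\int_{\partial\Omega}h\langle Z,\nu\rangle\ge-\varepsilon$.

The proof occupies this section. Decreasing $\varepsilon$, we may assume $H+h>\varepsilon$ on $\partial N$.

Embed $N$ isometrically in a closed connected $n$-manifold $\hat N$. Fix $\rho_0>0$ below its injectivity radius, so small that:

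* the closed $\rho_0$-neighbourhood $K'$ of $K$ lies in $\operatorname{int}N\setminus\operatorname{supp}h$;
* $\Delta(d_p^2/2)\le2n$ on every ball $B(p,\rho_0)$, where $d_p=\operatorname{dist}(p,\cdot)$.

Cutting off the gradient of the signed distance to $\partial N$ gives a field $Z_0$ on $\hat N$ with $|Z_0|\le1$, and with $Z_0=\nu$ and $\operatorname{div}Z_0=H$ on $\partial N$. Choose $q\in C^\infty(\hat N)$ such that:

* $q\le h-\varepsilon$ on $N$, with equality on $\operatorname{supp}h$ and near $\partial N$;
* $q\le-1-2n/\rho_0$ on $K'$;
* $q+\operatorname{div}Z_0>0$ on $\hat N\setminus N$.

### 3.1. A complete graph

For a function $v$, write $W=\sqrt{1+|\nabla v|^2}$ and $\mathcal Mv=\operatorname{div}(\nabla v/W)$.

**Lemma 6.** There are an open set $E\subset\hat N$ with $K\subset E\subset N$, and a function $v\in C^\infty(E)$, bounded below and tending to $+\infty$ at $\partial E$, such that
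$$\mathcal Mv=-q-e^{-v}.$$
Both $E$ and the epigraph $G=\{(x,t):x\in E,\ t>v(x)\}\subset\hat N\times\mathbb R$ are $\Lambda$-minimizing for some $\Lambda$. The topological boundary of $E$ is the support of its perimeter measure. Its regular part is smooth, with $H=-q$.

*Proof.* **The regularized equation.** For $0<\tau\le1$, put $\theta_\tau(t)=\tau t-e^{-t}$, and consider on $\hat N$ the equation
$$\mathcal Mv=\theta_\tau(v)-q.\tag{1}$$
Since $\theta_\tau$ is increasing, the maximum principle gives $|\theta_\tau(v)|\le\|q\|_\infty$. Hence
$$|\mathcal Mv|\le\Lambda:=2\|q\|_\infty,\qquad -C\le v\le C/\tau,$$
with $C$ independent of $\tau$.

Let $\Sigma$ be the graph of $v$, let $\mathbf n$ be its unit normal, and put $\Theta=1/W$. The Jacobi identity for vertical translations gives
$$\Delta_\Sigma\Theta=-\big(|A_\Sigma|^2+\operatorname{Ric}(\mathbf n,\mathbf n)\big)\Theta-\Theta^2\big(\theta_\tau'(v)|\nabla v|^2-\langle\nabla q,\nabla v\rangle\big)\le C_0\Theta,$$
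with $C_0$ independent of $\tau$. Also,
$$e^{\lambda v}\Delta_\Sigma e^{-\lambda v}=\lambda^2(1-\Theta^2)-\lambda\Theta\,\mathcal Mv .$$
At a maximum of $e^{-\lambda v}/\Theta$ we therefore have $\lambda^2(1-\Theta^2)-\lambda\Lambda\le C_0$. For a fixed large $\lambda$, this forces $\Theta\ge1/2$ at that point. Thus
$$We^{-\lambda v}\le2\max e^{-\lambda v}\le C\tag{2}$$
everywhere, uniformly in $\tau$.

These estimates also hold with $tq$ in place of $q$, for $t\in[0,1]$. For $t=0$ there is a constant solution, and the linearization is always invertible because $\theta_\tau'>0$. The continuity method and standard quasilinear estimates give a smooth solution $v_\tau$ of (1).

**The limit.** By (2), the functions $e^{-\lambda v_\tau}$ are uniformly bounded and uniformly Lipschitz. They converge uniformly along a sequence $\tau\to0$. Let $E$ be the open set where the limit is positive, and write the limit there as $e^{-\lambda v}$. By (2) and elliptic estimates, $v_\tau\to v$ smoothly on compact subsets of $E$. Off $E$, we have $v_\tau\to+\infty$. So $v$ satisfies the stated equation and has the stated boundary behaviour.

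**$K\subset E$.** For $p\in K$, let $b=-\sqrt{\rho_0^2-d_p^2}$ on $\overline{B(p,\rho_0)}$. Then $\mathcal Mb=\Delta(d_p^2/2)/\rho_0\le2n/\rho_0$. Since $b$ has infinite outward slope at the boundary, $v_\tau-b$ attains its maximum in the interior. At that point,
$$\theta_\tau(v_\tau)\le \mathcal Mb+q\le-1=\theta_\tau(0),$$
so $v_\tau\le0$ there. It follows that $v_\tau(p)\le0$, so $p\in E$.

**$E\subset N$.** Put $Z=\nabla v/W$. Let $\xi_T$ be a cutoff equal to $1$ on $(-\infty,T]$ and to $0$ on $[2T,\infty)$, with $-2/T\le\xi_T'\le0$. We have $\langle\nabla v,Z_0-Z\rangle\le|\nabla v|(1-|Z|)\le1$. Hence
$$\int_{E\setminus N}\xi_T(v)\operatorname{div}(Z_0-Z)=\int_{E\setminus N}|\xi_T'(v)|\langle\nabla v,Z_0-Z\rangle-\int_{E\cap\partial N}\xi_T(v)\big(1-\langle Z,\nu\rangle\big)\le\frac{2|\hat N|}{T}.$$
On $E\setminus N$ we have $\operatorname{div}(Z_0-Z)=\operatorname{div}Z_0+q+e^{-v}>0$. Letting $T\to\infty$ shows that the open set $E\setminus N$ is empty.

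**Minimality.** Extend the outward unit normal of the epigraph of $v_\tau$ by vertical translation. The resulting field has divergence bounded by $\Lambda$, so this epigraph is $\Lambda$-minimizing by the divergence theorem. By (G1), so is $G$, and so is the limit $E\times\mathbb R$ of the downward translates of $G$. Comparison on long cylinders shows that $E$ is $\Lambda$-minimizing.

Any point $y$ of the topological boundary of $E$ is a limit of points $x_j\in E$ with $v(x_j)\to\infty$. Applying (G1) to $G-(0,v(x_j))$ shows that $y$ lies in the support of the perimeter measure. The reverse inclusion is automatic.

Near a regular point of $\partial E\times\mathbb R$, the translated graphs converge in $C^1$, and their mean curvatures $-q-e^{-v}$ converge to $-q$. So the regular part of $\partial E$ satisfies $H=-q$ weakly, and is therefore smooth. ∎

From now on, $Z=\nabla v/W$ and $V=hZ$ on $E$. Property (a) holds on all of $E$. Moreover, $\operatorname{div}V$ is bounded, and
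$$\int_E\operatorname{div}V=\lim_{T\to\infty}\int_E|\xi_T'(v)|\,h\langle Z,\nabla v\rangle\ge0.\tag{3}$$

### 3.2. A corrector near the singular set

For a symmetric bilinear form $S$, let $m(S)$ be the minimum of $\operatorname{tr}_PS$ over all hyperplanes $P$. Note that $m(S+S')\ge m(S)+m(S')$.

Using an orthonormal frame at $x$, define the blow-up
$$E_{x,r}=r^{-1}\exp_x^{-1}\big(E\cap B(x,\rho_0)\big)\subset\mathbb R^n.$$

**Lemma 7.** Let $L,\eta>0$. There is a constant $C$ and, for all small $r>0$, there are functions $\psi_r\in C^\infty(\hat N)$ with the following properties.

1. $|\psi_r|\le Cr^2$, $|\nabla\psi_r|\le Cr$, and $m(\nabla^2\psi_r)\ge-\eta$.
2. If $r_j\to0$, $m(\nabla^2\psi_{r_j})(x_j)\le L$, and $E_{x_j,r_j}\to T$, then $0$ is not a singular point of $\partial T$.

*Proof.* For $n\le7$ take $\psi_r=0$. Assume $n\ge8$. Choose $J$ so that, for all small $r$, the balls of radius $4r$ about any $r$-separated set in $\hat N$ have overlap at most $J$.

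Let $\mathcal T$ be the space of minimizing sets in $\mathbb R^n$, including $\emptyset$ and $\mathbb R^n$. Fix a metric for $L^1_{\rm loc}$ convergence of sets. By (G1), $\mathcal T$ is compact. For $T\in\mathcal T$, let $S_T$ be the part of its singular set in $\overline{B_2}$.

*Claim.* There is $\varphi_T\in C_c^\infty(B_4)$ such that $m(D^2\varphi_T)\ge-\eta/(2J)$ everywhere and $m(D^2\varphi_T)>L+2\eta$ on $S_T$.

The function $\Phi(z)=-(1+|z|^2)^{-(n-4)/2}$ satisfies
$$D^2\Phi=(n-4)(1+|z|^2)^{-\frac{n-2}2}\Big(I-(n-2)\frac{z\otimes z}{1+|z|^2}\Big).$$
So $m(D^2\Phi)>0$ everywhere, and $m(D^2\Phi)\ge2^{-n}$ on $B_1$.

Since $\mathcal H^{n-2}(S_T)=0$, we can cover $S_T$ by finitely many balls $B(z_l,t_l)$, with $z_l\in S_T$ and $\sum t_l^{n-2}$ arbitrarily small. Consider the function
$$2^n(L+3\eta)\sum_lt_l^2\,\Phi\Big(\frac{z-z_l}{t_l}\Big).$$
Its Hessian has $m\ge0$ everywhere and $m>L+2\eta$ on $S_T$. The $l$-th summand equals $-t_l^{n-2}(t_l^2+|z-z_l|^2)^{-(n-4)/2}$. So the $C^2$ norm of the function outside $B_3$ is $O(\sum t_l^{n-2})$. Multiplying by a fixed cutoff, equal to $1$ on $B_3$ and supported in $B_4$, proves the claim.

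By (G2), each $T$ has an open neighbourhood $\mathcal U_T\subset\mathcal T$ such that $m(D^2\varphi_T)>L+2\eta$ on $S_{T'}$ for all $T'\in\mathcal U_T$. Take a finite subcover $\{\mathcal U_k\}$, with corresponding functions $\varphi_k$. Choose $\mu>0$ so that every $\mu$-ball in $\mathcal T$ lies in some $\mathcal U_k$.

Let $\{p_i\}$ be a maximal $r$-separated set in $\hat N$. Let $T^i\in\mathcal T$ be a nearest point to $E_{p_i,r}$. By (G1), their distance tends to $0$ as $r\to0$, uniformly in $i$. Choose $k(i)$ so that $\mathcal U_{k(i)}$ contains the $\mu$-ball about $T^i$, and set
$$\psi_r(x)=\sum_ir^2\varphi_{k(i)}\big(r^{-1}\exp_{p_i}^{-1}x\big).$$
Only finitely many functions $\varphi_k$ occur, and at most $J$ terms contribute at each point. For each term, the Riemannian value of $m$ differs from the Euclidean one by $O(r^2)$. This proves property 1.

For property 2, choose net points $p_{i_j}$ within distance $r_j$ of $x_j$. After passing to a subsequence, $k(i_j)=k$ is constant, and
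$$E_{p_{i_j},r_j}\to T'\in\mathcal U_k,\qquad r_j^{-1}\exp^{-1}_{p_{i_j}}x_j\to z\in\overline{B_1}.$$
The pair $(T',z)$ is congruent to $(T,0)$. If $z$ were singular, then $m(D^2\varphi_k)(z)>L+2\eta$. The other terms contribute at least $-\eta$. So $m(\nabla^2\psi_{r_j})(x_j)>L$ for large $j$, a contradiction. ∎

### 3.3. Pushing inward

Apply Lemma 7 with $L=2\max h+1$ and $\eta=\varepsilon/2$. Let $\delta$ be the signed distance to $\partial E$, positive in $E$. Put
$$s=r^{3/2},\qquad \ell=s+\psi_r,\qquad E'=\{\delta\ge\ell\}.$$
Then $\ell=s(1+o(1))$ as $r\to0$, and $E'$ is a compact subset of $E$.

For $a\in T_x\hat N$ with $|a|\le1$, define
$$\omega(x,a)=\delta\big(\exp_x(\ell(x)a)\big).$$
Note that $\omega(x,a)\ge\delta(x)-\ell(x)$.

Call $(x,a)$ a *contact pair* if $x\in E'$ and $\omega(x,a)=0$. In that case $|a|=1$, and the ball $B(x,\ell(x))\subset E$ touches $\partial E$ at $y=\exp_x(\ell(x)a)$. By (G3), $y$ is regular. So $\delta$ is smooth near $y$, and $\omega$ is smooth near $(x,a)$.

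Extend $a\in T_x\hat N$ to a field $a(z)$ near $x$ by radial parallel transport. Where $\omega$ is smooth, let $\nabla\omega(x,a)$ and $\nabla^2\omega(x,a)$ denote the gradient and Hessian at $x$ of $z\mapsto\omega(z,a(z))$. They depend continuously on $(x,a)$.

**Lemma 8.** If $r$ is small, then at every contact pair $\nabla\omega\ne0$ and
$$\mathcal E:=-\operatorname{tr}_{(\nabla\omega)^\perp}\nabla^2\omega-\langle V(x),\nabla\omega\rangle>0 .$$

*Proof.* Work in normal coordinates at $x$. All error terms below are uniform over contact pairs.

Let $A$ be the coordinate matrix of $-\nabla^2\delta(y)$. This is the second fundamental form of $\partial E$, extended so that $A(a,\cdot)=0$. The interior ball bounds the principal curvatures above by $C/s$, and their sum is $-q(y)$. Hence
$$|A|\le C/s,\qquad \operatorname{tr}A=-q(y)+O(s).$$
At $y$ we have $d\delta=-\langle a,\cdot\rangle$ by the Gauss lemma, and the coordinate Hessian of $\delta$ is $-A+O(s)$.

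The map $e(z,t)=\exp_z(ta(z))$ has the form $z+ta(z)+t^2e_2(z,t)$, where $e_2$ is smooth with uniform bounds. Also $Da(0)=0$ and $e(0,t)=ta$. So at $z=0$, the map $z\mapsto e(z,\ell(z))$ has first derivative $I+a\otimes d\ell+O(s^2)$ and second derivative $a\otimes\nabla^2\ell+O(s)$. The chain rule and $A(a,\cdot)=0$ give
$$\nabla\omega=-a+O(r),\qquad\nabla^2\omega=-A-\nabla^2\psi_r+O(s).$$
Using $A(a,\cdot)=0$ again, we get $\operatorname{tr}_{(\nabla\omega)^\perp}A=\operatorname{tr}A+O(r^2/s)$, and $r^2/s\to0$.

Since $y\in N$, we have $-q(y)\ge\varepsilon-h(x)-O(s)$. Therefore
$$\mathcal E\ge\varepsilon+m(\nabla^2\psi_r)(x)-h(x)\big(1-\langle Z(x),a\rangle\big)-o(1).\tag{4}$$
If $m(\nabla^2\psi_r)(x)>L$, the right side is positive for small $r$. At the remaining contact pairs, $m(\nabla^2\psi_r)(x)\ge-\varepsilon/2$. So it suffices to show that $\langle Z(x),a\rangle\to1$ uniformly at those pairs.

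Take any sequence $(x_j,a_j)$ of such pairs with $r_j\to0$, and choose frames in which $a_j=e_n$. A subsequence of $E_{x_j,r_j}$ converges to some $T$. Since $\ell_j:=\ell(x_j)=o(r_j)$, we have $0\in\partial T$. By Lemma 7, this point is regular.

By (G2), the boundaries converge in $C^1$ near $0$. Hence the blow-ups at the smaller scale, $E_{x_j,\ell_j}$, converge to the half-space $\{z_n<1\}$.

Now blow up $G$ at $(x_j,v(x_j))$ at scale $\ell_j$. A subsequential limit is a minimizing set in $\mathbb R^{n+1}$. It lies in $\{z_n\le1\}$ and has $0$ on its boundary. By (G3), it is $\{z_n<0\}$. By (G2), the outward normals $(Z,-1/W)(x_j)$ of $G$ converge to $(e_n,0)$. Thus $\langle Z(x_j),a_j\rangle\to1$ along a subsequence. Since the sequence was arbitrary, the convergence is uniform. ∎

### 3.4. Smoothing

Fix a small $r$. The contact pairs form a compact set. Choose a compact neighbourhood $\mathcal V$ of it in the closed unit ball bundle over $E$, on which $\omega$ is smooth, $\nabla\omega\ne0$ and $\mathcal E>0$.

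For a hyperplane $P$, the projection $(\nabla\omega)_P$ vanishes only if $P=(\nabla\omega)^\perp$. By compactness, there is therefore a constant $C_1$ such that
$$C_1|(\nabla\omega)_P|^2-\operatorname{tr}_P\nabla^2\omega-\langle V,\nabla\omega\rangle>0\tag{5}$$
on $\mathcal V$, for *every* hyperplane $P$.

Let $\beta(t)=e^{1/t}$ for $t<0$, and $\beta(t)=0$ for $t\ge0$. Then $\beta'<0$ on $(-\infty,0)$, and $\beta''/|\beta'|\to\infty$ as $t\uparrow0$. Define the continuous function
$$\Psi(x)=\int_{\{a\in T_x\hat N:\ |a|\le1\}}\beta(\omega(x,a))\,da .$$
It vanishes on $E'$. It is positive off $E'$, because density of the regular points implies that every point of $\partial E$ is a limit of points with $\delta<0$.

By compactness, $E'$ has an open neighbourhood $U\subset E$ with the following property. If $x\in U$ and $\omega(x,a)\le0$, then $(x,a)$ is interior to $\mathcal V$ and $\beta''(\omega)\ge C_1|\beta'(\omega)|$. In particular, $\Psi$ is smooth on $U$.

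Parallel transport preserves $da$, so we may differentiate under the integral. By (5), at every point of $U\setminus E'$ and for every hyperplane $P$,
$$\operatorname{tr}_P\nabla^2\Psi+\langle V,\nabla\Psi\rangle=\int\Big[\beta''|(\nabla\omega)_P|^2-|\beta'|\big(\operatorname{tr}_P\nabla^2\omega+\langle V,\nabla\omega\rangle\big)\Big]da>0 .$$

Let $t>0$ be a regular value of $\Psi|_U$ with $t<\min_{\hat N\setminus U}\Psi$. Set $\Omega=\{\Psi\le t\}\subset U$. Taking $P=T\partial\Omega$ and dividing by $|\nabla\Psi|$ gives (b).

Finally, $\{\delta\ge2s\}\subset\Omega\subset E$. So $K\subset\operatorname{int}\Omega$ for small $r$, and as $r\to0$,
$$\int_{\partial\Omega}\langle V,\nu\rangle=\int_\Omega\operatorname{div}V\longrightarrow\int_E\operatorname{div}V .$$
By (3), property (c) holds for small $r$. This proves Proposition 5. ∎

## 4. Proof of Theorem 2

Put $c=4(n-1)/(n-2)$ and $\kappa_0=4/c$. For $u>0$, the metric $u^{4/(n-2)}g$ has $R>0$ and $H>0$ exactly when
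$$-c\Delta u+Ru>0\ \text{ on }\Omega,\qquad c\,\partial_\nu u+2Hu>0\ \text{ on }\partial\Omega.\tag{6}$$

**Lemma 9** (cf. [WZu, C2]). Let $V$ be a smooth vector field on a domain $\Omega$ such that
$$R-2\operatorname{div}V-\kappa_0|V|^2>0\ \text{ on }\Omega,\qquad H+\langle V,\nu\rangle>0\ \text{ on }\partial\Omega.$$
Then (6) has a positive solution.

*Proof.* By the divergence theorem,
$$\int_\Omega(c|\nabla u|^2+Ru^2)-2\int_{\partial\Omega}\langle V,\nu\rangle u^2=\int_\Omega \Big(c\big|\nabla u-\tfrac2cuV\big|^2+\big(R-2\operatorname{div}V-\kappa_0|V|^2\big)u^2\Big) .$$
So this quadratic form has positive first eigenvalue on each component. A positive first eigenfunction satisfies $c\,\partial_\nu u=2\langle V,\nu\rangle u$, and hence satisfies (6). ∎

The next lemma is the only place in this proof where completeness is used.

**Lemma 10.** Let $M$ be complete, connected and noncompact. Let $K_1$ be a connected domain, let $\alpha>0$, and let $b$ be a continuous function on $M$. There is a compact set $K_2$ with the following property.

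For every $\sigma>0$ there are a connected domain $N$ with $K_1\subset\operatorname{int}N$, and a smooth $h\ge0$ on $N$, such that:

* $h=0$ near $K_1$, and $H+h>b$ on $\partial N$;
* $h+|\nabla h|\le\sigma$ on $N\cap K_2$;
* on $N\setminus K_2$, we have $|\nabla h|\le\alpha h^2$ and $\inf h>0$.

*Proof.* Take a smooth proper function $\rho$, bounded below, with $|\nabla\rho|\le1$ and $\rho<0$ on $K_1$. Put $K_2=\{\rho\le1\}$. Let $\xi$ be a cutoff equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For a large regular value $T$ of $\rho$, set
$$h=\frac{\xi(\rho)}{\alpha(T-\rho)}.$$
Let $N$ be the component of $\{\rho\le T'\}$ containing $K_1$, where $T'<T$. As $T'\uparrow T$, the mean curvature of $\partial N$ stays bounded while $h|_{\partial N}\to\infty$. So all the properties hold for $T'$ close to $T$. ∎

### Part 1

Put $f=\frac\gamma2\log w$ and $\kappa=4/\gamma$. If $\gamma=0$, take $f=0$ and $\kappa=1$. Then
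$$S:=R-2\Delta f-\kappa|\nabla f|^2>0,\qquad\kappa>\frac{n-1}n>\kappa_0 .$$
If $M$ is compact, apply Lemma 9 with $\Omega=M$ and $V=\nabla f$. Otherwise, choose a connected domain $K_1$ with $K\subset\operatorname{int}K_1$.

The quadratic form
$$(\kappa-\kappa_0)x^2-2(1-\kappa_0)xy+(2-\kappa_0)y^2$$
has determinant $\kappa\frac n{n-1}-1>0$. So it is at least $2\alpha y^2$ for some $\alpha>0$. Apply Lemma 10 with this $\alpha$, with $b=|\nabla f|$, and with $2\sigma<\min_{K_2}S$. Then
$$S+2\alpha h^2-2|\nabla h|>0\quad\text{on }N.$$

Set $\tilde g=e^{2f/(n-1)}g$ and $\tilde h=e^{-f/(n-1)}h$. Mean curvature transforms by $\tilde H=e^{-f/(n-1)}(H+\partial_\nu f)$. So Proposition 5 applies to $(N,\tilde g,\tilde h,K_1)$, and gives $\Omega$ and $\tilde Z$.

With respect to $g$, the field $Z=e^{f/(n-1)}\tilde Z$ satisfies $|Z|\le1$ and
$$h\big(\operatorname{div}Z+\langle\nabla f,Z\rangle\big)\le-h^2+C\varepsilon\ \text{ on }\Omega,\qquad H+\langle\nabla f+hZ,\nu\rangle>0\ \text{ on }\partial\Omega.$$
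Here $C$ is independent of $\varepsilon$. For $V=\nabla f+hZ$ we obtain
$$\begin{aligned}R-2\operatorname{div}V-\kappa_0|V|^2&\ge S+(\kappa-\kappa_0)|\nabla f|^2-2(1-\kappa_0)h|\nabla f|+(2-\kappa_0)h^2-2|\nabla h|-2C\varepsilon\\&\ge S+2\alpha h^2-2|\nabla h|-2C\varepsilon .\end{aligned}$$
This is positive for small $\varepsilon$. Apply Lemma 9 and (D) to the component of $\Omega$ containing $K_1$. ∎

### Part 2

The statement is trivial for compact $M$, so assume $M$ is noncompact. Take $K_1$ as above, and apply Lemma 10 with $\alpha=1/8$ and $b=0$. Fix two nonnegative functions:

* $\chi\in C_c^\infty(M)$ with $\chi=1$ on $K_2$;
* $\zeta\in C_c^\infty(\operatorname{int}K_1)$ with $\int\zeta=1$.

For small $\sigma\in(0,1)$, apply Proposition 5 to $(N,g,h,K_1)$. Choose $\varepsilon\le\sigma$ so small that $\varepsilon\le h/8$ on $N\setminus K_2$. Then $V=hZ$ satisfies
$$\operatorname{div}V\le|\nabla h|-h^2+\varepsilon h\le\sigma\chi-\tfrac34h^2 .$$

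Define
$$Q(u)=\int_\Omega\big(c|\nabla u|^2+3\sigma\chi u^2\big)-2\int_{\partial\Omega}\langle V,\nu\rangle u^2 .$$
The divergence theorem and the inequality $4|u||V||\nabla u|\le4|\nabla u|^2+h^2u^2$ give
$$Q(u)\ge\int_\Omega\Big((c-4)|\nabla u|^2+\big(\sigma\chi+\tfrac12h^2\big)u^2\Big).\tag{7}$$
So $Q$ is coercive on $H^1(\Omega)$.

Let $u$ minimize $Q$ subject to $\int\zeta u=1$. Then $u$ is smooth, and with $\lambda=Q(u)>0$,
$$-c\Delta u+3\sigma\chi u=\lambda\zeta,\qquad c\,\partial_\nu u=2\langle V,\nu\rangle u .$$
Testing with the negative part of $u$ shows that $u\ge0$. By the strong maximum principle and the Hopf lemma, $u>0$ on the component $\Omega_0$ containing $K_1$.

Property (c) gives
$$\lambda\le Q(1)\le3\sigma\int_M\chi+2\sigma.$$
By (7) and the Poincaré inequality on the fixed domain $K_1$, we have $u\to1$ in $H^1(K_1)$ as $\sigma\to0$. By the equation, the convergence is smooth on compact subsets of $\operatorname{int}K_1$.

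Fix $\xi\in C_c^\infty(\operatorname{int}K_1;[0,1])$ equal to $1$ near $K$, and put $\tilde u=\xi+(1-\xi)u$. For small $\sigma$, this function satisfies (6) on $\Omega_0$:

* On $\operatorname{supp}\xi$, we have $-c\Delta\tilde u+R\tilde u\to R>0$ uniformly.
* Elsewhere, $-c\Delta\tilde u+R\tilde u=(R-3\sigma\chi)u+\lambda\zeta>0$.
* On $\partial\Omega_0$, we have $c\,\partial_\nu\tilde u+2H\tilde u=2(H+\langle V,\nu\rangle)u>0$.

Since $\tilde u=1$ near $K$, an application of (D) completes the proof. ∎

## 5. Proofs of Theorems 3 and 1

**Proof of Theorem 3.** Let $F$ be locally constant outside the compact set $K$, and take $\Omega$ from Theorem 2. Then $F$ is constant on each component of $\partial\Omega$.

Extend $F|_\Omega$ over the second half of $D\Omega$ as follows. On a collar of each boundary component, follow a path from that constant value to a base point of $B$. Send everything else to the base point. On the second half this map factors through a tree, so $D\Omega\to B$ represents $F_*[M]$.

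The manifold $D\Omega$ has a PSC metric, and it is spin if $M$ is. If $M$ is closed, use $M$ itself instead of the double.

In [CCZ], a domination of a closed manifold $B$ is a quasi-proper map of nonzero degree whose limit set $\bigcap_K\overline{F(M\setminus K)}$ is discrete, hence finite. Compose $F$ with a self-map of $B$, homotopic to the identity, that collapses disjoint small balls about these points. The composite has the same degree and is locally constant outside a compact set. So the first assertion applies. ∎

**Proof of Theorem 1.** If $X$ is nonorientable, the orientation cover of $Y\#X$ again has the form $Y\#X'$. So we may assume $X$ is oriented.

*Part 1.* Suppose a complete metric satisfying $(P_\gamma)$ exists. Apply Theorem 3 to the collapsing map $Y\#X\to Y$. This gives a closed connected PSC manifold $Y'$ and a map $F:Y'\to Y$ of degree one.

The class $[Y']\frown F^*(\alpha_1\smile\dots\smile\alpha_{n-2})$ is mapped by $F_*$ to a nonspherical class, so it is itself nonspherical. But on a closed oriented PSC manifold every class of this form is spherical, by [SY2, Theorem 1.3] or [J, Theorem 1.1]. This is a contradiction.

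*Part 2.* By Kazdan [Ka], a manifold with a complete metric that has $R\ge0$ and is not Ricci-flat has a complete PSC metric. So by Part 1, the given metric is Ricci-flat.

The product $\alpha_1\smile\dots\smile\alpha_{n-2}$ is nonzero, and the cup product is alternating on the free abelian group $H^1(Y;\mathbb Z)$. Hence $b_1(Y)\ge n-2\ge1$. In particular, $Y$ has a connected triple cover.

If $X$ were noncompact, the induced cover of $Y\#X$ would have at least three ends. This contradicts the Cheeger–Gromoll splitting theorem, so $X$ is compact. Bochner's theorem now gives $n-2$ independent parallel vector fields. The metric is therefore locally a product of $\mathbb R^{n-2}$ with a Ricci-flat surface, and so it is flat.

*Part 3.* Let $N$ be $Y$ minus an open ball. Every smooth function on $Y$ that is negative somewhere is a scalar curvature [KW]. So $N$ has a metric $g_0$ with $R_0>0$.

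Solve $-\Delta_0u=1$ with $u|_{\partial N}=0$. Then $g=u^{-2}g_0$ is complete on $\operatorname{int}N\cong Y\#\mathbb R^n$. For $w=u^{(n-1)/2}$,
$$R_g=u^2R_0+2(n-1)u\Delta_0u-n(n-1)|du|_0^2,\qquad\frac{\Delta_gw}w=\frac{n-1}2u\Delta_0u-\frac{(n-1)^2}4|du|_0^2 .$$
Therefore
$$-\gamma_n\Delta_gw+R_gw=(u^2R_0+2u)\,w>0.$$
For $\gamma>\gamma_n$, replace $w$ by $w^{\gamma_n/\gamma}$. ∎

**Remark.** Theorem 3 transfers to complete manifolds every closed obstruction that is inherited under domination. For example, the recent preprint [O] states that closed oriented PSC manifolds are rationally inessential. Granting that result, Part 1 of Theorem 1 holds for every rationally essential $Y$, including every closed oriented aspherical $Y$. None of Theorems 1–4 depends on [O].

## 6. Proof of Theorem 4

Statement 1 implies statements 2 and 3: pass to the infinite cyclic cover, rescale, and for statement 3 take a long piece.

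For the converses, we first show that either statement 2 or statement 3 implies the following.

$(*)$ There are a domain $\Omega\subset X\times(0,1)$ whose double has a PSC metric, and a smooth function $\rho$ on $X\times[0,1]$, such that: $\rho<0$ on $X\times\{0\}$; $\rho>0$ on $X\times\{1\}$; the value $0$ is regular; and $\rho^{-1}(0)\subset\operatorname{int}\Omega$.

Under statement 2, this follows from Theorem 2 after identifying $\mathbb R$ with $(0,1)$.

Under statement 3, smooth and rescale a distance function to obtain $\rho$ and $t_0>\pi/n$ with the following properties: $|\nabla\rho|<1$, the value $0$ is regular, $\rho<-t_0$ on $X\times\{0\}$, and $\rho>t_0$ on $X\times\{1\}$.

Choose a smooth $\vartheta:\mathbb R\to[0,\pi/n)$ that vanishes near $0$, has $|\vartheta'|\le1$, and equals a constant close to $\pi/n$ outside $[-t_0,t_0]$. Put
$$h=(n-1)\tan\big(\tfrac n2\vartheta(\rho)\big).$$
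If that constant is close enough to $\pi/n$, then $H+h>0$ on the boundary. Also,
$$2|\nabla h|<n(n-1)+\tfrac n{n-1}h^2.$$

Apply Proposition 5 with $K=\rho^{-1}(0)$. For $V=hZ$ and small $\varepsilon$,
$$R-2\operatorname{div}V-\kappa_0|V|^2\ge R+\tfrac n{n-1}h^2-2|\nabla h|-2\varepsilon h>0 .$$
Lemma 9 and (D) give $(*)$.

It remains to deduce statement 1 from $(*)$. We use the following standard form of the surgery theorem [GL2, EF].

> Let $\mathcal W$ be a compact cobordism between closed $n$-manifolds $M_0$ and $M_1$, where $n\ge5$ and $M_1$ is connected. Suppose there is a retraction $p:\mathcal W\to M_1$ such that $T\mathcal W$ is stably isomorphic to $p^*TM_1$. If $M_0$ has a PSC metric, then so does $M_1$.

(Surgery below the middle dimension makes $(\mathcal W,M_1)$ two-connected. Then $M_1$ is obtained from $M_0$ by surgeries of codimension at least three.)

Choose $\eta\in(0,1)$ so that $[-\eta,\eta]$ consists of regular values of $\rho$ and $\rho^{-1}[-\eta,\eta]\subset\operatorname{int}\Omega$. In $(X\times[0,1])\times\mathbb R^2$, with points $(z,y)$, set
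$$\mathcal W=\{z\in\Omega,\ y_1=\rho(z),\ |y_2|\le1,\ |y|\ge\eta\}\ \cup\ \{|y|=\eta,\ \rho(z)\le y_1\}.$$
The first piece is $\Omega\times[-1,1]$ with an interior tube removed. The second piece is attached along the boundary of that tube.

Both pieces lie in the frontier of the region $\{|y|\ge\eta,\ \rho(z)\le y_1\}$, and they meet transversally. After rounding corners, $\mathcal W$ is therefore a compact two-sided hypersurface avoiding $\{y=0\}$. Its boundary is the disjoint union of
$$\partial(\Omega\times[-1,1])\cong D\Omega\qquad\text{and}\qquad X\times\{0\}\times\{|y|=\eta\}\cong X\times S^1 .$$

Projection to $X$, together with $y/|y|$, gives a retraction $p:\mathcal W\to X\times S^1$. Two-sidedness gives $T\mathcal W\oplus\mathbb R\cong p^*T(X\times S^1)\oplus\mathbb R^2$. Hence $X\times S^1$ has a PSC metric. ∎
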